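\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eh}{\mathrm{eh}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\RZ}{RZ}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
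\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\title{$F$-injective complete intersections are Du Bois}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $F$-injective local complete intersections over an algebraically closed field of characteristic $p>0$ are Du Bois, in every dimension and for every $p$. The same holds for log canonical hypersurfaces. No resolution of singularities is assumed. As an application, we obtain a Chevalley--Warning theorem for the eh-cohomology of the structure sheaf.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex variety $X$ is Du Bois if $\cO_X$ agrees with the zeroth graded piece $\underline{\cO}_X$ of the Deligne--Du Bois complex. The class contains all log canonical singularities \cite{KK10}, and it is the natural setting for many vanishing and base change theorems.

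Its accepted counterpart in positive characteristic is $F$-injectivity. Schwede \cite{Sch09} proved that a complex variety with a dense set of $F$-injective reductions is Du Bois, and Bhatt--Schwede--Takagi \cite{BST17} derived the converse from the weak ordinarity conjecture. Kawakami--Witaszek \cite{KW24} extended this comparison to higher Du Bois singularities. These theorems compare two different characteristics. However, the Du Bois condition also makes sense in characteristic $p$ itself.

\begin{definition}\label{def:DB}
Let $X$ be a separated scheme of finite type over a perfect field. We denote by $\underline{\cO}_X$ the derived direct image of $\cO_{\eh}$ from the eh-site to the Zariski site of $X$. We say that $X$ is \emph{Du Bois} if $\cO_X\to\underline{\cO}_X$ is a quasi-isomorphism.
\end{definition}

One may therefore ask whether an $F$-injective singularity is itself Du Bois. For an isolated normal $F$-injective singularity with a log resolution $\pi\colon Y\to X$, Kawakami--Witaszek prove an injectivity statement on local cohomology, which they call the \emph{pseudo-Du Bois} property. The Du Bois property asks for more, namely $R^i\pi_*\cO_Y(-E)=0$ for $i>0$, where $E$ is the reduced exceptional divisor. This is a statement of Grauert--Riemenschneider type, and such statements fail in general in characteristic $p$. Vanishing theorems of this kind are known for smooth varieties \cite{CR11}, and for mild singularities in dimension three or in extreme cohomological degrees \cite{BKR25,Kaw26}. There is a second difficulty. The sheaf $\mathcal{H}^0(\underline{\cO}_X)$ is understood unconditionally \cite{HK18}, but the computation of higher eh-cohomology in \cite{Gei06,KW24} assumes strong resolution of singularities, even for smooth $X$.

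The goal of this article is to answer the question for local complete intersections. Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

\begin{theoremA}[Theorem \ref{thm:DB}]\label{thm:A}
Let $X$ be a separated scheme of finite type over $k$. Assume that one of the following holds.
\begin{enumerate}
\item $X$ is an $F$-injective local complete intersection.
\item $X$ is cut out in an open set $U\subseteq\bA^n$ by a regular sequence of polynomials $h_1,\dots,h_r$, and $(U,\operatorname{div}(h_1\cdots h_r))$ is log canonical.
\end{enumerate}
Then $X$ is Du Bois.
\end{theoremA}

\noindent There is no restriction on $p$, on the dimension, or on the singular locus, and $X$ need not be normal or admit a resolution. For isolated singularities with a log resolution we obtain the vanishing of $R^i\pi_*\cO_Y(-E)$ in all positive degrees (Corollary \ref{cor:isolated}).

The method also has a global consequence, with no assumption on singularities.

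\begin{theoremA}[Theorem \ref{thm:CW}]\label{thm:B}
Let $Z\subseteq\bP^n_k$ be the zero scheme of forms of positive degrees $d_1,\dots,d_r$, where $d_1+\dots+d_r\le n$. Then
\[
H^0_{\eh}(Z,\cO)=k\qquad\text{and}\qquad H^i_{\eh}(Z,\cO)=0\ \text{ for } i>0.
\]
\end{theoremA}

\noindent Bloch--Esnault--Levine \cite{BEL05} and Berthelot--Bloch--Esnault \cite{BBE07} proved cohomological forms of the Chevalley--Warning theorem for singular varieties, in motivic and Witt vector cohomology with rational coefficients. Theorem \ref{thm:B} is a statement modulo $p$, so it also excludes classes killed by Frobenius.

\subsection{Outline of the proof of Theorem \ref{thm:A}}
We replace a resolution by the Riemann--Zariski space $\RZ(X)$, the limit of all blow-ups of $X$. Every nonzero ideal $\fa$ becomes invertible there, and we write $\cO(v(\fa))$ for its inverse. Both theorems are deduced from the following result.

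\begin{theoremA}[Theorem \ref{thm:vanishing}]\label{thm:C}
Let $X\subseteq\bA^n_k$ be an affine open set and let $\fa$ be a nonzero ideal with $\lct(X,\fa)>1$. Then $R\Gamma(\RZ(X),\cO(v(\fa)))=\cO(X)$.
\end{theoremA}

We pass from $\cO$ to $\cO(v(\fa))$ in finitely many small steps. To kill the cohomology of one step, we move the generic point of $X$ along a polynomial curve. A general element of $\fa$ is constant to high order on this curve, while the contact of the curve with $\fa$ is bounded at all valuations simultaneously. The class then spreads over a non-archimedean disc and vanishes near its boundary, which forces it to be zero.

The curve is only defined over an extension of $k(X)$, and in characteristic $p$ an extension can kill cohomology. It cannot do so if it is the function field of a projective variety whose Euler characteristic is prime to $p$ on all sufficiently high models. We find such a variety of curves by a count of equations and unknowns in the manner of Tsen, in which an equation or unknown of degree $j$ is counted with the largest power of $p$ dividing $j$. The count succeeds precisely because $\lct(X,\fa)>1$.

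Euler characteristics were used as a substitute for degrees of closed points by Esnault--Levine--Wittenberg \cite{ELW15}. The idea of getting rational curves from deformations of arcs appears in \cite{IK03}. Our computation on discs adapts the Frobenius proofs of the Brian\c{c}on--Skoda theorem \cite{HH90} and of the theorem of Huneke and Itoh \cite{Hun87,Ito88}. Its untwisted case is close to the projective bundle formula for cdh-cohomology in \cite{EM23}.

\subsection{Remaining cases}
We treat only the structure sheaf. We do not decide whether the higher $F$-injective complete intersections of \cite{KW24} are higher Du Bois in characteristic $p$, nor whether arbitrary $F$-pure rings are Du Bois.

\section{Preliminaries}

\subsection{Notation and terminology}
A \emph{variety} is an integral separated scheme of finite type over a field. A sheaf is \emph{acyclic} if all its cohomology groups vanish, including $H^0$. A scheme is \emph{$F$-injective} if Frobenius acts injectively on the local cohomology of its local rings. The \emph{$p$-part} of a positive integer is the largest power of $p$ dividing it.

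Log canonical thresholds are defined using all divisors over the variety. Let $X$ be smooth and let $Z=V(\fa)$. Write $J_m(X)$ for the scheme of maps $\Spec k[s]/(s^m)\to X$. Zhu \cite{Zhu17}, extending a theorem of Musta\c{t}\u{a}, proved without resolution of singularities that
\begin{equation}\label{eq:Zhu}
\lct(X,\fa)=\inf_{m\ge1}\frac{\codim(J_m(Z),J_m(X))}{m}.
\end{equation}

\subsection{Riemann--Zariski spaces}\label{ss:RZ}
For a subring $A$ of a field $L$, let $\RZ(L/A)$ be the spectral space of valuation rings of $L$ containing $A$. We identify its points with valuations $v$, written additively and of arbitrary rank. For a variety $X$ and a field $L\supseteq k(X)$ we define $\RZ(L/X)$ by gluing, and we put $\RZ(X)=\RZ(k(X)/X)$.

For a finite subset or finitely generated fractional ideal $\fa\ne0$ of $L$, put $v(\fa)=\min_{a\in\fa}v(a)$. A \emph{weight} is a function of $v$ of the form
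\[
\varphi=\tfrac1N\bigl(v(\fa)-v(\fb)\bigr),\qquad N\ge1.
\]
It is \emph{integral} if one can take $N=1$. Weights are closed under $\bQ$-linear combinations, minima and maxima, and $\{\varphi\ge0\}$ is a quasi-compact open set. We define a sheaf $\cO(\varphi)$ by
\[
\Gamma(U,\cO(\varphi))=\{g\in L\mid v(g)+\varphi(v)\ge0\text{ for all }v\in U\}.
\]
Its stalk at $v$ is given by the single inequality at $v$. For an ideal $I$ on $X$, we write $\sqrt{I}$ for the radical of $I\cO$ on $\RZ(X)$. Thus $\sqrt{I}=\bigcup_N\cO(-v(I)/N)$. For any two weights there is an exact sequence
\begin{equation}\label{eq:MV}
0\to\cO(\min(\varphi_1,\varphi_2))\to\cO(\varphi_1)\oplus\cO(\varphi_2)\to\cO(\max(\varphi_1,\varphi_2))\to0.
\end{equation}

We use the following standard facts.
\begin{enumerate}
\item[(R1)] Cohomology of spectral spaces commutes with filtered colimits of sheaves and with cofiltered limits of spaces \cite[Tag 0A37]{Stacks}. In particular, let $K\subseteq L$, let $D\subseteq\RZ(L/A)$ be a quasi-compact open set, and let $f\colon D\to\RZ(K/A)$ be the restriction map. The stalk of $R^if_*\mathcal{F}$ at a valuation ring $V$ is $H^i(D\cap\RZ(L/V),\mathcal{F})$.
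\item[(R2)] Let $U$ be a quasi-compact open set, let $0\neq a\in\cO(U)$, and let $g$ be a section of $\cO(\varphi)$ over $U\cap\{v(a)=0\}$. Then $a^ng$ is a section over $U$ for $n\gg0$. Indeed, the inequality at the valuation ring $\cO_v[1/a]$ gives such an $n$ near each $v\in U$.
\item[(R3)] For a finite set $S\subseteq L^\times$, let $Y_S$ be the projective $A$-scheme glued from the rings $A[S/g]$ with $g\in S$. Then $\RZ(L/A)=\varprojlim Y_S$ as locally ringed spaces. By (R2), the direct image of $\cO(\varphi)$ on $Y_S$ is quasi-coherent. By (R1), the colimit of its cohomology groups is the cohomology of $\cO(\varphi)$. Hence the latter commutes with localisation of $A$.
\end{enumerate}

\subsection{Closed discs}
Let $V$ be a valuation ring containing $k$, with fraction field $K$, valuation $v$ and value group $\Gamma$. Elements of $\Gamma_\bQ$ define weights on $\RZ(K(s)/V)$, which we call \emph{constant}. For $\rho\in\Gamma_\bQ$, consider the closed disc
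\[
D_\rho=\{w\in\RZ(K(s)/V)\mid w(s)\ge\rho\}
\]
and its Gauss point $w_\rho(\sum c_js^j)=\min_j(v(c_j)+j\rho)$. A weight is \emph{small} if it has the form $\frac1Nw(\fb)$, where $\fb\subseteq K[s]$ is a finite set of polynomials of degree less than $N$. Constant weights are small. Small weights are closed under minima and under adding constants.

\begin{proposition}\label{prop:disc}
Let $\varphi$ be a weight on $D_\rho$.
\begin{enumerate}
\item $H^i(D_\rho,\cO(\varphi))=0$ for $i\ge2$.
\item If $\varphi$ is small, then $H^1(D_\rho,\cO(\varphi))=0$ and
\[
H^0(D_\rho,\cO(\varphi))=\{g\in K[s]\mid w_\rho(g)+\varphi(w_\rho)\ge0\}.
\]
\end{enumerate}
\end{proposition}

The proof is given in the appendix. We record two consequences.

\begin{corollary}\label{cor:small}
Let $0\ne\fa\subseteq k[x_1,\dots,x_n]$ be generated in degrees at most $d$, and let $c\ge0$ be rational with $cd<1$. Then $R\Gamma(\RZ(X),\cO(c\,v(\fa)))=\cO(X)$ for every affine open set $X\subseteq\bA^n$. In particular, $R\Gamma(\RZ(X),\cO)=\cO(X)$.
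\end{corollary}

\begin{proof}
By (R3) we may take $X=\bA^n$. By (R1) and Proposition \ref{prop:disc}, the derived direct image on $\RZ(\bA^{n-1})$ is $\cO(c\,v(\fa'))[x_n]$, where $\fa'$ is generated by the coefficients in $x_n$ of the generators of $\fa$. We conclude by induction on $n$.
\end{proof}

\begin{corollary}\label{cor:Bertini}
Let $X$ be an affine variety and let $\fa=(a_1,\dots,a_r)\neq0$. On $X'=X\times\bA^r$ put $H=\sum y_ja_j$, $\alpha=v(\fa)$ and $\beta=v(H)$. Let $f\colon\RZ(X')\to\RZ(X)$ be the projection. For finitely many weights $\varphi_i$ on $\RZ(X)$ and rational numbers $\theta_i\in[0,1)$, we have
\[
Rf_*\cO\bigl(\min\nolimits_i(\varphi_i+\theta_i(\beta-\alpha))\bigr)=\cO(\min\nolimits_i\varphi_i)[y_1,\dots,y_r].
\]
\end{corollary}

\begin{proof}
We compute the stalk at a valuation ring $V$. Choose $j$ with $\fa V=a_jV$. We may replace the coordinate $y_j$ of $V[y_1,\dots,y_r]$ by $s=H/a_j$, and then $\beta-\alpha=w(s)$. The weight is constant in the other coordinates and small in $s$. Apply Proposition \ref{prop:disc} first to the other coordinates and then to $s$.
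\end{proof}

\subsection{The eh-topology and Riemann--Zariski spaces}
The eh-topology on separated $k$-schemes of finite type is generated by \'etale coverings and abstract blow-ups \cite{Gei06}. Strictly henselian valuation rings give a conservative family of points \cite{GK15}.

Fix an injective resolution $\bE$ of $\cO_{\eh}$, so that $\bE(T)$ computes $R\Gamma_{\eh}(T,\cO)$. Extend it to all $k$-algebras by filtered colimits. If $R_{\rm red}$ is a valuation ring, then
\begin{equation}\label{eq:E}
\bE(R)\simeq R_{\rm red}.
\end{equation}
Indeed, $\bE$ ignores nilpotents and satisfies \'etale descent. The strict local rings of a valuation ring are valuation rings, and on these $\cO\to\bE$ is a quasi-isomorphism.

Suppose now that $\RZ(L/A)=\varprojlim Y$, where the $Y$ are finitely presented projective $A$-schemes, and let $I\subseteq A$ be a finitely generated ideal. Zariski descent, (R1) and \eqref{eq:E} give
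\begin{equation}\label{eq:limit}
\varinjlim_Y\ \bE(Y\otimes_AA/I)\simeq R\Gamma\bigl(\RZ(L/A),\cO/\sqrt I\bigr).
\end{equation}
The same holds over a non-affine base variety.

\begin{proposition}\label{prop:eh}
Let $X\subseteq\bP^n$ be open and let $T\subseteq X$ be a closed subscheme with ideal $I$. Then the natural map
\[
H^i_{\eh}(T,\cO)\to H^i\bigl(\RZ(X),\cO/\sqrt I\bigr)
\]
is injective for all $i$.
\end{proposition}

\begin{proof}
By \eqref{eq:limit}, it suffices to show that $H^i_{\eh}(T,\cO)\to H^i_{\eh}(T\times_{\bP^n}Y,\cO)$ is injective for every blow-up $Y\to\bP^n$.

For a $T$-scheme $T'$, a \emph{modification of the line} over $T'$ is a proper morphism $Y'\to U$ of finite presentation, where $U\subseteq\bA^1_{T'}$ is a quasi-compact open neighbourhood of the zero section, which is an isomorphism over an open set that is dense in every fibre over $T'$. These form a cofiltered category. Let $Y'_0$ be the preimage of the zero section, and put
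\[
\mathbb{F}(T')=\varinjlim_{Y'}\bE(Y'_0).
\]
This is a complex of presheaves in non-negative degrees, with a map $\bE\to\mathbb{F}$.

We claim that $\bE(V)\to\mathbb{F}(V)$ is a quasi-isomorphism for every valuation ring $V$, with fraction field $K$ say. A nonzero finitely generated ideal of $V[s]$ is a scalar multiple of an ideal containing a polynomial with a unit coefficient. Its blow-up is flat and of finite type over $V$, hence of finite presentation \cite{RG71}, and so it is a modification of the line. Conversely, near the zero section every modification is dominated by such a blow-up \cite[Tag 081T]{Stacks}. Thus \eqref{eq:limit} gives
\[
\mathbb{F}(V)\simeq R\Gamma\bigl(\RZ(K(s)/V[s]),\cO/\sqrt{(s)}\bigr).
\]
Now $\sqrt{(s)}=\bigcup_Ns\cdot\cO((1-\frac1N)w(s))$. By Proposition \ref{prop:disc}, the right-hand side is $V[s]/sV[s]=V$, which proves the claim. So $\bE\to\mathbb{F}$ induces an isomorphism on eh-hypercohomology. Consequently $H^i(\bE(T))\to H^i(\mathbb{F}(T))$ is injective.

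It remains to realise $T\times_{\bP^n}Y$ as some $Y'_0$. Choose a form $G\ne0$ such that $Y\to\bP^n$ is an isomorphism over $\{G\ne0\}$. Let $g(s)=1+\sum_{j=1}^{n+1}g_js^j$, where the $g_j$ are general matrices of size $n+1$. For a fixed $t\in\bP^n$, the vectors $g(s)t$ at $n+1$ distinct nonzero values of $s$ can be prescribed arbitrarily. Hence the condition $G(g(s)t)\equiv0$ has codimension at least $n+1$ in the space of the $g_j$. For general $g$ it therefore holds for no $t$. The pullback of $Y$ along $(t,s)\mapsto g(s)t$, over $T\times\{\det g\ne0\}$, is the required modification.
\end{proof}

\section{Vanishing on Riemann--Zariski spaces}

\subsection{Extensions that do not kill cohomology}

\begin{definition}
A finitely generated field extension $L/K$ has \emph{unit Euler characteristic} if it has a projective model $W$ over $K$ such that $\chi(W',\cO_{W'})$ is prime to $p$ for every projective model $W'$ dominating $W$. Euler characteristics are computed over $K$.
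\end{definition}

\begin{lemma}\label{lem:trace}
Let $X$ be an affine variety, let $K/k(X)$ be a finite extension, and let $\varphi'\le\varphi$ be weights on $\RZ(K/X)$. The pullback
\[
H^i\bigl(\RZ(K/X),\cO(\varphi)/\cO(\varphi')\bigr)\to H^i\bigl(\RZ(L/X),\cO(\varphi)/\cO(\varphi')\bigr)
\]
is injective in each of the following cases.
\begin{enumerate}
\item $L/K$ is finite of degree prime to $p$.
\item $L/K$ has unit Euler characteristic, and $\varphi,\varphi'$ are integral.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a valuation ring $V$ of $K$, the space $\RZ(L/V)$ is the spectrum of the integral closure of $V$ in $L$. By (R1) and (R2), the sheaves $\cO(\varphi)$ and $\cO(\varphi')$ have no higher direct images. The field trace preserves the inequalities defining them, so it splits the pullback.

(2) The inclusion $\cO(\varphi')\to\cO(\varphi)$ is the pullback of a two-term complex $P$ of line bundles on a projective model $Y\to X$ of $K$. Let $\xi$ lie in the kernel. By (R1), after replacing $Y$ we may assume that $\xi\in H^i(Y,P)$ and $f^*\xi=0$ for a projective model $f\colon\mathcal{W}\to Y$ of $L$ whose generic fibre dominates $W$. By flattening \cite{RG71}, we may also assume that $f$ is flat.

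Then $\mathcal{E}=Rf_*\cO_{\mathcal{W}}$ is a perfect complex whose rank $\chi$ is prime to $p$. The unit, the multiplication of $\mathcal{E}$ and the trace give maps
\[
\cO_Y\to\mathcal{E}\to R\mathcal{H}om(\mathcal{E},\mathcal{E})\to\cO_Y,
\]
whose composition is $\chi$. Hence $P\to P\otimes^L\mathcal{E}=Rf_*f^*P$ is split injective, and $\xi=0$.
\end{proof}

\subsection{A curve through the generic point}

\begin{setting}\label{setting}
Let $X\subseteq\bA^n$ be an affine open set with coordinates $x=(x_1,\dots,x_n)$. Let $\fa=(a_1,\dots,a_r)$ be an ideal generated by nonzero polynomials, and assume that $\lct(X,\fa)>1$.
\end{setting}

\begin{proposition}\label{prop:curve}
With the notation of Setting \ref{setting}, let $H$ be a polynomial. There is an integer $M$ with the following property. For every extension $K$ of $k(X)$ there exist an extension $L/K$ with unit Euler characteristic, an integer $1\le m\le M$, and a non-constant curve
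\[
\gamma(s)=x+\gamma_1s+\dots+\gamma_{M-1}s^{M-1},\qquad\gamma_j\in L^n,
\]
such that the following hold.
\begin{enumerate}
\item $H(\gamma(s))\equiv H(x)\pmod{s^m}$.
\item Let $v\in\RZ(L/X)$ and put $\nu=\min_{j\ge1}v(\gamma_j)/j$. For some $i$ and some $0\le j<m$, the coefficient of $s^j$ in $a_i(\gamma(s))$ has valuation exactly $j\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall only use the proposition when $\fa\ne\cO_X$, and we make this assumption. Then $c=\lct(X,\fa)$ satisfies $1<c\le n$. Take $M=p^l$, where
\begin{equation}\label{eq:l}
(c-1)(p-1)\,l>n-c.
\end{equation}
Write the points of $J=J_M(X)$ as $x+\sum_{0<j<M}u_js^j$, and give the coordinates $u_{ij}$ of $u_j$ degree $j$. For $q\mid M$, let $J^q\subseteq J$ be the locus where $u_j=0$ for all $j$ not divisible by $q$. Thus $J^M=X$ consists of the constant jets. Put $C=J_M(V(\fa))$. Since $C\cap J^q\cong J_{M/q}(V(\fa))$, formula \eqref{eq:Zhu} gives
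\begin{equation}\label{eq:dim}
\dim(C\cap J^q)\le(n-c)M/q.
\end{equation}

\smallskip
\emph{Step 1: equations that exclude $C$.} We choose homogeneous polynomials $\Theta$ in the $u_{ij}$, one at a time, until they have no common zero on $C\setminus X$. At each moment, let $Z$ be the zero set in $C\setminus X$ of those already chosen. We proceed in stages $q=M/p,\dots,p,1$. At the start of stage $q$ we have $Z\cap J^{pq}=\emptyset$.

Let $e_q$ be the least common multiple of the integers $j<M$ with $p$-part at most $q$. Its $p$-part is $q$. The powers $u_{ij}^{e_q/j}$ for these $j$ have common zero set $J^{pq}$, so they have no common zero on $Z$. A general linear combination $\Theta$ of them therefore lowers the dimension of every non-empty set $Z\cap J^{q'}$ with $q'\mid M$. We add such equations until $Z\cap J^q=\emptyset$, and then pass to the next stage.

Let $N_q$ be the number of chosen equations whose degree is divisible by $q$. Each of them lowered the dimension of $Z\cap J^q$. This set is a union of one-dimensional $\mathbb{G}_m$-orbits, so \eqref{eq:dim} gives $N_q\le(n-c)M/q$. Put
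\[
\lambda=\sum_{0<j<M}(\text{$p$-part of }j)=l(p-1)M/p.
\]
The sum of the $p$-parts of the degrees of the $\Theta$ is
\begin{equation}\label{eq:count}
N_1+\sum_{q=p,\dots,M/p}\Bigl(q-\frac qp\Bigr)N_q\le(n-c)\Bigl(\lambda+\frac Mp\Bigr).
\end{equation}

\smallskip
\emph{Step 2: a sheaf with Euler characteristic prime to $p$.} Let $S=K[u_{ij}]$. For $0<j<M$, let $H_j\in S$ be the coefficient of $s^j$ in $H(x+\sum_t u_ts^t)$. It is homogeneous of degree $j$. The alternating sum of the Hilbert series of the Koszul homology modules of all the $H_j$ and all the $\Theta$ is
\[
P(z)=\frac{\prod_\Theta(1-z^{\deg\Theta})}{\prod_{0<j<M}(1-z^j)^{n-1}}.
\]
Modulo $p$, the order of vanishing of $1-z^j$ at $z=1$ is the $p$-part of $j$. By \eqref{eq:count} and \eqref{eq:l}, the reduction of $P$ modulo $p$ has a pole at $z=1$, of order at least
\[
(n-1)\lambda-(n-c)\Bigl(\lambda+\frac Mp\Bigr)=\frac Mp\bigl((c-1)(p-1)l-(n-c)\bigr)>0.
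\]
So this reduction is not a polynomial. Hence some Koszul homology module $Q$ has $\dim_KQ_t$ prime to $p$ for infinitely many $t$. For $t\gg0$, this dimension is the Euler characteristic of the coherent sheaf on $\Proj S$ associated with $Q(t)$. That sheaf is supported on the zero locus of the $H_j$ and the $\Theta$.

By d\'evissage, some integral closed subscheme $W$ of this locus carries a coherent sheaf with Euler characteristic prime to $p$. Choose $W$ of minimal dimension. Then
\[
\chi(\mathcal{F})\equiv\operatorname{rk}(\mathcal{F})\,\chi(\cO_W)\pmod p
\]
for every bounded coherent complex $\mathcal{F}$ on $W$. It follows that $\chi(\cO_{W'})\equiv\chi(\cO_W)\not\equiv0$ for every projective birational morphism $W'\to W$. Thus $L=K(W)$ has unit Euler characteristic.

\smallskip
\emph{Step 3: the curve.} Inverting the nonzero homogeneous elements of the homogeneous coordinate ring of $W$ gives a ring $L[t^{\pm1}]$, where $t$ has some degree $g\ge1$. Setting $t=1$, we obtain a non-constant $L$-point of $J$ at which the $H_j$ and the $\Theta$ vanish. It has the form $\gamma(s^g)$. Put $m=\lceil M/g\rceil$. Then (1) holds.

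For (2), extend $v$ to $\overline L$ and choose $\tau\in\overline L$ with $v(\tau^g)=-\nu$. The jet $\gamma((\tau s)^g)$ has integral coefficients. Its reduction is a non-constant jet of $X$ at which all the $\Theta$ vanish. By Step 1, the reduction does not lie in $C$. So some $a_i(\gamma((\tau s)^g))$ has a unit coefficient in a degree $gj<M$. This is (2).
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanishing}
With the notation of Setting \ref{setting}, we have
\[
R\Gamma(\RZ(X),\cO(v(\fa)))=\cO(X).
\]
\end{theorem}

\begin{proof}
By Corollary \ref{cor:small} we may assume that $\fa\ne\cO_X$. Let $X'$, $H$, $\alpha$ and $\beta$ be as in Corollary \ref{cor:Bertini}, so that $0\le\alpha\le\beta$ on $\RZ(X')$. From now on $x$ denotes all the coordinates of $X'$. Since $\lct(X',\fa)>1$, Proposition \ref{prop:curve} applies to $(X',\fa,H)$ and gives an integer $M$. Let $d\ge1$ bound the degrees of the $a_i$. Choose $N>2dM$ prime to $p$, and put $\varepsilon=1/N$.

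We have $R\Gamma(\RZ(X),\cO(2\varepsilon\alpha))=\cO(X)$ by Corollary \ref{cor:small}. So it suffices to show that $\cO((c+\varepsilon^2)\alpha)/\cO(c\alpha)$ is acyclic on $\RZ(X)$ for every multiple $c$ of $\varepsilon^2$ with $2\varepsilon\le c<1$. Consider the following weights on $\RZ(X')$:
\begin{equation}\label{eq:psi}
\psi=(c+\varepsilon^2)\beta-2\varepsilon(\beta-\alpha),\qquad
\psi'=\min\bigl(\psi,\ c\beta-\varepsilon(\beta-\alpha)\bigr).
\end{equation}
Apply Corollary \ref{cor:Bertini} with the numbers $c+\varepsilon^2-2\varepsilon$ and $c-\varepsilon$, which lie in $[0,1)$. The derived direct images of $\cO(\psi)$ and $\cO(\psi')$ on $\RZ(X)$ are $\cO((c+\varepsilon^2)\alpha)[y]$ and $\cO(c\alpha)[y]$. Hence it suffices to show that
\[
\cS=\cO(\psi)/\cO(\psi')
\]
is acyclic on $\RZ(X')$. Note that
\begin{equation}\label{eq:support}
\psi=\psi'\quad\text{wherever}\quad\alpha\le(1-\varepsilon)\beta.
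\end{equation}
In particular, $\cS$ is supported on the closed set $\{\beta>0\}$.

Let $K$ be obtained from $k(X')$ by adjoining $N^2$-th roots of $H$ and of the $a_i$. Its degree is prime to $p$, and $\psi,\psi'$ are integral over $K$. Take $L$, $m$, $\gamma$ and the weight $\nu$ from Proposition \ref{prop:curve}. Put $B=\RZ(L/X')$, and let $\cS_B$ be the sheaf $\cO(\psi)/\cO(\psi')$ on $B$. By Lemma \ref{lem:trace}, the pullback
\begin{equation}\label{eq:pullback}
H^i(\RZ(X'),\cS)\to H^i(B,\cS_B)
\end{equation}
is injective. We show that it is zero.

We regard weights on $B$, such as $\beta$ and $\nu$, as weights on $\RZ(L(s)/X')$. Put
\[
\sigma=\frac{2\beta}{2m-1},\qquad\rho=\sigma-\nu,\qquad D=\{w\in\RZ(L(s)/X')\mid w(s)\ge\rho\}.
\]
Thus $D\to B$ is a family of closed discs. On $D$ consider the weight
\[
\wt\alpha=\min\bigl(\beta,\ w(a_1(\gamma(s))),\dots,w(a_r(\gamma(s)))\bigr).
\]
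Define $\wt\psi$ and $\wt\psi'$ by \eqref{eq:psi}, with $\wt\alpha$ in place of $\alpha$ and with the same $\beta$. Put $\wt\cS=\cO(\wt\psi)/\cO(\wt\psi')$. The analogue of \eqref{eq:support} holds, so $\wt\cS$ is supported on $D^+=D\cap\{\beta>0\}$.

\begin{claim}\label{cl:acyclic}
The sheaf $\wt\cS$ is acyclic on $D$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:acyclic}]
By (R1), it suffices to prove this on the disc $D_\rho$ over each valuation ring in $B$. There $\beta$ is constant. The polynomials $a_i(\gamma(s))$ have degree less than $dM$, and $2\varepsilon dM<1$. So $\wt\psi$ and $\wt\psi'$ are small. By Proposition \ref{prop:curve}(2), for some $j<m$ we have
\[
\wt\alpha(w_\rho)\le j\nu+j\rho=j\sigma\le\Bigl(1-\frac1{2m-1}\Bigr)\beta\le(1-\varepsilon)\beta.
\]
Thus $\wt\psi(w_\rho)=\wt\psi'(w_\rho)$. By Proposition \ref{prop:disc}, the inclusion $\cO(\wt\psi')\subseteq\cO(\wt\psi)$ induces an isomorphism on the cohomology of $D_\rho$.
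\end{proof}

\begin{claim}\label{cl:factor}
The map \eqref{eq:pullback} factors through $H^i(D,\wt\cS)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:factor}]
For a polynomial $G$ over $k$, the coefficient of $s^j$ in $G(\gamma(s))$ has valuation at least $j\nu$. Hence on $D^+$ we have
\[
w\bigl(G(\gamma(s))-G(x)\bigr)\ge\sigma>0,\qquad
w\bigl(H(\gamma(s))-H(x)\bigr)\ge m\sigma>\beta,
\]
where the second estimate uses Proposition \ref{prop:curve}(1). Since $\gamma(0)=x$, the substitution $x\mapsto\gamma(s)$ embeds $k(X')$ in $L(s)$. By the first estimate, $\gamma(s)$ and $x$ have the same centre on $X'$ for every $w\in D^+$. So restriction along this embedding is a continuous map $D^+\to\RZ(X')$.

By the second estimate, this map pulls $\beta$ back to $\beta$. As $\alpha\le\beta$ on $\RZ(X')$, it pulls $\alpha$ back to $\wt\alpha$. We obtain a map
\[
H^i(\RZ(X'),\cS)\to H^i(D^+,\wt\cS)=H^i(D,\wt\cS).
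\]

Put $B^+=B\cap\{\beta>0\}$. Composing the $s$-adic valuation with a valuation of $L$ defines a continuous section $e\colon B^+\to D^+$. Along $e$ we have $\wt\alpha=\alpha$, so evaluation at $s=0$ gives a map $e^{-1}\wt\cS\to\cS_B|_{B^+}$. It induces
\[
H^i(D^+,\wt\cS)\to H^i(B^+,\cS_B)=H^i(B,\cS_B).
\]
Substituting $\gamma(s)$ for $x$ and then setting $s=0$ is the inclusion $k(X')\subseteq L$. Therefore the composition of the two maps is \eqref{eq:pullback}.
\end{proof}

By the two claims, the injective map \eqref{eq:pullback} is zero. Hence $\cS$ is acyclic.
\end{proof}

\subsection{Log canonical ideals}

\begin{corollary}\label{cor:lc}
Let $X\subseteq\bA^n$ be an affine open set and let $\fb\neq0$ be an ideal with $\lct(X,\fb)\ge1$. For every rational $0\le c<1$, we have
\[
R\Gamma(\RZ(X),\cO(c\,v(\fb)))=\cO(X).
\]
If $\fb=(h)$, then $R\Gamma(\RZ(X),\sqrt{(h)})=h\,\cO(X)$.
\end{corollary}

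\begin{proof}
Fix $N\ge1$ and consider $\fa=\fb+(z^N)$ on $X\times\bA^1$. Jet schemes commute with products, so \eqref{eq:Zhu} gives $\lct(\fa)\ge1+1/N$. Put $\beta=v(\fb)$ and $\iota=v(\fa)=\min(\beta,Nv(z))$. Up to multiplication by $z^N$, the following is a case of \eqref{eq:MV}:
\[
0\to\cO(\iota)\to\cO\oplus\cO(\beta)\xrightarrow{(1,\,-z^N)}\cO(\beta-\iota)\to0.
\]
Let $f\colon\RZ(X\times\bA^1)\to\RZ(X)$ be the projection. We have
\[
f_*\cO(\beta-\iota)=\bigoplus_{j\ge0}\cO\bigl(\min(j/N,1)\beta\bigr)z^j.
\]
Indeed, a section is a polynomial in $z$. The Gauss points $w_0$ and $w_{\beta/N}$ impose the stated conditions on its coefficients, and these conditions are sufficient term by term. Proposition \ref{prop:disc} now gives
\[
f_*\cO(\iota)=\cO[z],\qquad R^1f_*\cO(\iota)=\bigoplus_{0<j<N}\bigl(\cO(j\beta/N)/\cO\bigr)z^j,
\]
and the higher direct images vanish. By Corollary \ref{cor:small} and Theorem \ref{thm:vanishing}, the map $\cO[z]\to Rf_*\cO(\iota)$ is an isomorphism on cohomology. So each $\cO(j\beta/N)/\cO$ is acyclic, which proves the first assertion. The second follows because $\sqrt{(h)}=\bigcup_{c<1}h\cdot\cO(c\,v(h))$.
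\end{proof}

\section{$F$-injective implies Du Bois}

Let $I_1,\dots,I_r$ be nonzero ideals on a variety. Put $I=\sum I_j$, and put $I_J=\prod_{j\in J}I_j$ for $J\subseteq\{1,\dots,r\}$. On the Riemann--Zariski space, the inclusions with alternating signs give an exact sequence
\begin{equation}\label{eq:Cech}
0\to\sqrt{I_{\{1,\dots,r\}}}\to\dots\to\bigoplus_{|J|=2}\sqrt{I_J}\to\bigoplus_j\sqrt{I_j}\to\cO\to\cO/\sqrt I\to0.
\end{equation}
To see this, note that $\sqrt{I_J}=\bigcap_{j\in J}\sqrt{I_j}$ and that in each stalk the ideals $\sqrt{I_j}$ form a chain. The largest one is $\sqrt I$. Adding its index to a non-empty set $J$ does not change $\sqrt{I_J}$, so the remaining terms cancel in pairs.

\begin{theorem}\label{thm:DB}
Under either assumption of Theorem \ref{thm:A}, the scheme $X$ is Du Bois.
\end{theorem}

\begin{proof}
The statement is local. We first reduce (1) to (2). Near a closed point with ideal $\m$, write $X$ as the zero scheme of a regular sequence of polynomials $h_1,\dots,h_r$ in an affine open set $U\subseteq\bA^n$. A Gorenstein $F$-injective ring is $F$-pure, and Fedder's criterion gives $(h_1\cdots h_r)^{p-1}\notin\m^{[p]}$ \cite{Fed83}. After shrinking $U$, the pair $(U,\operatorname{div}(h_1\cdots h_r))$ is $F$-pure. It is therefore log canonical \cite[Theorem 3.3]{HW02}.

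Now assume (2), with $U$ affine, and put $I=(h_1,\dots,h_r)$. Each product $h_J=\prod_{j\in J}h_j$ has $\lct(U,h_J)\ge1$. By Corollary \ref{cor:lc},
\[
R\Gamma\bigl(\RZ(U),\sqrt{(h_J)}\bigr)=h_J\,\cO(U).
\]
By \eqref{eq:Cech}, the complex with terms $\bigoplus_{|J|=i}h_J\cO(U)$ computes $R\Gamma(\RZ(U),\cO/\sqrt I)$. This is the Koszul complex of $h_1,\dots,h_r$. Hence the composition
\[
\cO(X)\to R\Gamma_{\eh}(X,\cO)\to R\Gamma\bigl(\RZ(U),\cO/\sqrt I\bigr)
\]
is a quasi-isomorphism. The second map is injective on cohomology by Proposition \ref{prop:eh}. So the first map is a quasi-isomorphism.
\end{proof}

In the terminology of \cite{KW24}, the next corollary says that $X$ is Du Bois along $\pi$.

\begin{corollary}\label{cor:isolated}
Let $X$ be a normal $F$-injective local complete intersection which is smooth away from a closed point $x$. Let $\pi\colon Y\to X$ be a proper birational morphism which is an isomorphism away from $x$. Assume that $Y$ is smooth and that $E=\pi^{-1}(x)_{\rm red}$ is a simple normal crossing divisor. Then $R^i\pi_*\cO_Y(-E)=0$ for all $i>0$.
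\end{corollary}

\begin{proof}
The schemes $X$, $Y$, $E$ and $\{x\}$ are $F$-injective local complete intersections, so they are Du Bois. The abstract blow-up triangle for eh-cohomology \cite[Proposition 3.2]{Gei06} therefore reads
\[
\cO_X\to k(x)\oplus R\pi_*\cO_Y\to R\pi_*\cO_E\xrightarrow{+1}.
\]
It identifies $R\pi_*\cO_Y(-E)$ with the ideal sheaf of $x$.
\end{proof}

\section{Applications to equations of small degree}

By Corollary \ref{cor:small}, a line bundle on $\bP^n$ has the same cohomology as its pullback to $\RZ(\bP^n)$. We denote the pullback of $\cO_{\bP^n}(j)$ by $\mathcal{L}^j$.

\begin{lemma}\label{lem:Fano}
Let $I$ be the ideal sheaf of a hypersurface $\{G=0\}\subseteq\bP^n$ of degree $1\le d\le n$. Then $\sqrt I$ is acyclic on $\RZ(\bP^n)$.
\end{lemma}

\begin{proof}
Let $\m$ be the ideal of the origin of $\bA^{n+1}$, and put $\fb=(G)+\m^{d+1}$. Then $\lct(\fb)\ge(n+1)/(d+1)\ge1$. Put $\mu=v(\m)$ and $\varphi=v(G)-d\mu$. The weight $\varphi$ is the pullback of $v(I)$ along the restriction map $f\colon\RZ(\bA^{n+1})\to\RZ(\bP^n)$.

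Fix a rational number $0<c'<1$ and put $c=(d+c')/(d+1)$. Then
\[
c\,v(\fb)=\min(\chi_1,\chi_2),\qquad\chi_1=c\varphi+cd\,\mu,\qquad\chi_2=(d+c')\mu,
\]
and $d-1<cd<d$.

We compute $Rf_*$ at a valuation ring $V$. Choose a coordinate $t$ of $\bA^{n+1}$ such that the ratios of all coordinates to $t$ lie in $V$. The relevant space is the disc $w(t)\ge0$, on which $\mu=w(t)$. The weights $\chi_1-(d-1)\mu$ and $\chi_2-d\mu$ are small. By Proposition \ref{prop:disc},
\[
Rf_*\cO(\chi_1)=\bigoplus_{j>-d}\cO(c\varphi)\otimes\mathcal{L}^j,\qquad
Rf_*\cO(\chi_2)=\bigoplus_{j\ge-d}\mathcal{L}^j.
\]
A section of $\cO(\max(\chi_1,\chi_2))$ on the disc is a Laurent polynomial $\sum_{j\ge-d}g_jt^j$. The Gauss point $w_0$ gives $v(g_j)+c\varphi\ge0$, and the Gauss point $w_\varphi$ gives $v(g_{-d})+c'\varphi\ge0$. These conditions are sufficient term by term. By \eqref{eq:MV},
\[
f_*\cO(c\,v(\fb))=\bigoplus_{j>-d}\mathcal{L}^j,\qquad
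R^1f_*\cO(c\,v(\fb))=\bigl(\cO(c'\varphi)/\cO\bigr)\otimes\mathcal{L}^{-d}.
\]

Since $d\le n$, the cohomology of the first sheaf is $\cO(\bA^{n+1})$ in degree zero. By Corollary \ref{cor:lc}, this is already the whole cohomology of $\cO(c\,v(\fb))$. Hence the second sheaf is acyclic. So is $\mathcal{L}^{-d}$, and therefore so is
\[
\cO(c'\varphi)\otimes\mathcal{L}^{-d}\cong\cO((c'-1)\varphi).
\]
The union of the sheaves on the right, as $c'$ tends to $1$, is $\sqrt I$.
\end{proof}

\begin{theorem}\label{thm:CW}
With the notation of Theorem \ref{thm:B}, we have $R\Gamma_{\eh}(Z,\cO)=k$.
\end{theorem}

\begin{proof}
We may assume that the forms are nonzero. Let $I_1,\dots,I_r$ be their ideal sheaves and put $I=\sum I_j$. For non-empty $J$, the ideal $I_J$ defines a hypersurface of degree at most $n$. Lemma \ref{lem:Fano} and \eqref{eq:Cech} give
\[
R\Gamma\bigl(\RZ(\bP^n),\cO/\sqrt I\bigr)=R\Gamma(\RZ(\bP^n),\cO)=k.
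\]
We conclude by Proposition \ref{prop:eh}.
\end{proof}

\section{Appendix: cohomology of a closed disc}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
Write $D=D_\rho$.

\smallskip
\emph{Step 1: global sections.} Let $\varphi=\frac1Nw(\fb)$ be small. The disc contains the order valuations at the closed points of $\bA^1_K$, and $0\le\varphi<1$ at each of them. So a section of $\cO(\varphi)$ is a polynomial. Every polynomial $g$ satisfies $w(g)\ge w_\rho(g)$ on $D$, and hence also $\varphi\ge\varphi(w_\rho)$ on $D$. This gives the formula for $H^0$.

\smallskip
\emph{Step 2: reduction to two open sets.} We have $D=\RZ(K(s)/V[ts^j])$, where $j\ge1$ and $t\in K^\times$ satisfy $v(t)=-j\rho$. Let $S$ and $Y_S$ be as in (R3). The graded $V$-algebra generated by $S$ in degree one has free graded pieces, whose ranks grow at most linearly. So the closed fibre of its $\Proj$ has dimension at most one. Two general $k$-linear combinations $f,g$ of the elements of $S$ have no common zero on this fibre, and by properness they have none at all.

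Thus $Y_S$ is covered by two affine open sets, with preimages
\[
U_f=\{w(f)\le w(g)\},\qquad U_g=\{w(g)\le w(f)\}.
\]
This proves (1). For (2), we must show that every section $z$ of $\cO(\varphi)$ on $U_f\cap U_g$ is a sum of sections on $U_f$ and on $U_g$.

Multiplying $f$ and $g$ by the same rational function, we may assume that they are coprime polynomials. Put $\iota=\min(w(f),w(g))$. By (R2), after replacing $f$ and $g$ by powers, $h=zfg$ satisfies
\begin{equation}\label{eq:h}
w(h)+\varphi\ge2\iota\quad\text{on }D.
\end{equation}
As in Step 1, $h$ is a polynomial. It suffices to find $a,b\in K[s]$ with
\begin{equation}\label{eq:ab}
h=af+bg,\qquad w(a)+\varphi\ge\iota,\qquad w(b)+\varphi\ge\iota\quad\text{on }D,
\end{equation}
because then $z=a/g+b/f$ is the required decomposition.

\smallskip
\emph{Step 3: the case where $K$ is algebraically closed.} Rescaling, we may assume that $\rho=0$ and $\iota(w_0)=\varphi(w_0)=0$. Then $f$, $g$, $h$ and $\fb$ lie in $V[s]$. One of $f,g$, say $f$, has a unit coefficient, and so does some $c_1\in\fb$.

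Put $I=(f,g)\subseteq V[s]$. By \eqref{eq:h} and the valuative criterion, $h^Nc$ is integral over $I^{2N}$ for each $c\in\fb$. Hence there is a constant $C$ such that, for all large $q=p^e$ and for $n=\lfloor q/N\rfloor$,
\begin{equation}\label{eq:integral}
h^qc^n\in I^{2q-C}\qquad(c\in\fb).
\end{equation}
In particular,
\[
(f^Cc_1^n)\,h^q\in I^{2q}\subseteq(f^q,g^q).
\]
The polynomial $f^Cc_1^n$ has a unit coefficient. Since $\deg c_1<N$, it has degree less than $q$ for large $q$. It is then part of a basis of $V[s]$ over the subring $V[s^q]$ of $q$-th powers. Taking the corresponding coordinate and extracting $q$-th roots, we get $h=af+bg$ with $a,b\in V[s]$.

Choose a finitely generated $k$-subalgebra $A\subseteq V$ over which all these polynomials and the equations of integral dependence are defined, and in which a coefficient of $f$ is invertible. From now on $I=(f,g)\subseteq A[s]$, and \eqref{eq:integral} holds in $A[s]$. If $I$ is the unit ideal, then $\iota=0$ and \eqref{eq:ab} is clear. Otherwise $f,g$ is a regular sequence, because $A[s]/(f)$ is flat over $A$ and $g$ is a unit on its generic fibre. Therefore
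\[
I^{2q-C}\cap(f^q,g^q)=I^{q-C}(f^q,g^q),
\]
and the syzygies of $f^q,g^q$ are generated by $(g^q,-f^q)$. Applying this to $h^qc^n=(a^qc^n)f^q+(b^qc^n)g^q$, we get
\[
a^qc^n,\ b^qc^n\in I^{q-C}.
\]
Let $q$ tend to infinity. Every discrete valuation $w$ that is non-negative on $A[s]$ then satisfies $w(a^Nc)\ge w(I^N)$ and $w(b^Nc)\ge w(I^N)$. As $A[s]$ is Noetherian, $a^Nc$ and $b^Nc$ are integral over $I^N$ for all $c\in\fb$. This proves \eqref{eq:ab}.

\smallskip
\emph{Step 4: descent.} Extend $v$ to $\overline K$. The disc over $\overline K$ maps onto $D$, and Step 3 gives a solution $(\bar a,\bar b)$ of \eqref{eq:ab} over $\overline K$. Any other solution of $h=af+bg$ has the form $(\bar a+ug,\ \bar b-uf)$ with $u\in\overline K[s]$. If it satisfies the two inequalities at $w_\rho$, then $w_\rho(u)+\varphi(w_\rho)\ge0$. By Step 1, $u$ is then a global section of $\cO(\varphi)$, so the inequalities hold everywhere. It therefore suffices to find a solution over $K$ satisfying the inequalities at $w_\rho$.

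After bounding the degrees, the solutions of $h=af+bg$ form an affine subspace $\Lambda$ of a coordinate space over $\overline K$, and $\Lambda$ is defined over $K$. The inequalities at $w_\rho$ are lower bounds on the valuations of the coordinates. Rescale the coordinates over $\overline K$ so that all these bounds are zero. Among the maximal minors of a basis of the direction space of $\Lambda$, choose one of least valuation, and let $J$ be its set of coordinates. By Cramer's rule, a direction vector whose coordinates in $J$ are integral has all its coordinates integral.

Since $(\bar a,\bar b)$ is an integral point of $\Lambda$, the unique point of $\Lambda$ whose coordinates in $J$ vanish is also integral. This point is defined over $K$, which concludes the proof.
\end{proof}

\end{document}
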